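\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\q}[1]{\mathcal{#1}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Non-integral density and anomalous dissipation]{Non-integral density and anomalous dissipation for the parabolic Ginzburg-Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q56, 53E10, 35B25, 35C07}
\keywords{Ginzburg-Landau, Brakke flow, quantization, travelling wave}

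\begin{abstract}
The energy of solutions to the parabolic Ginzburg-Landau equation is known to concentrate on a rectifiable Brakke flow of codimension two. We show that, in every dimension $d\ge3$, neither the density of this flow nor its loss of mass is quantized. For each real number $\theta\ge2$, we construct finite energy solutions whose limit is a smooth compact mean curvature flow with multiplicity $\theta$, up to its extinction. We then construct solutions with locally finite energy whose limit is a motionless plane, with a multiplicity which decreases continuously and strictly in time.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$. We are interested in the limit $\e\to0$ of solutions $u_\e:\R^d\times[0,+\infty)\to\CC$ to
\begin{equation}\label{pgl}\tag{PGL$_\e$}
\partial_tu_\e-\Delta u_\e=\frac1{\e^2}u_\e(1-|u_\e|^2),\qquad u_\e(\cdot,0)=u_\e^0 .
\end{equation}
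This is the gradient flow of the energy
\[
E_\e(u)=\int e_\e(u),\qquad e_\e(u)=\frac{|\nabla u|^2}2+V_\e(u),\qquad V_\e(u)=\frac{(1-|u|^2)^2}{4\e^2}.
\]
A vortex of degree one carries an energy close to $\pi|\ln\e|$ per unit of $(d-2)$-dimensional volume. One therefore studies the measures
\[
\mu_\e^t=\frac{e_\e(u_\e)(x,t)}{|\ln\e|}\,dx .
\]

Building on the work of Ambrosio and Soner \cite{AS}, Bethuel, Orlandi and Smets \cite{BOS1} described their limits under the sole assumption
\begin{equation}\label{H0}\tag{$H_0$}
E_\e(u_\e^0)\le M_0|\ln\e|.
\end{equation}
Along a subsequence, $\mu_\e^t$ converges to the sum of a smooth density and of a measure $\pi\theta(x,t)\q H^{d-2}\llcorner\Sigma^t$. The latter is a rectifiable mean curvature flow in the sense of Brakke \cite{Br}. D.~C\^ote and R.~C\^ote \cite{CC} reached the same conclusion when
\begin{equation}\label{H1}\tag{$H_1$}
u_\e^0\in L^\infty(\R^d),\qquad\sup_{x\in\R^d}\int_{B(x,1)}e_\e(u_\e^0)\le M_0|\ln\e|,
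\end{equation}
which allows filaments of infinite length.

These theorems leave open whether the multiplicity $\theta$ is an integer, that is, whether the limit counts vortices. Integrality holds for the Allen-Cahn equation, by Ilmanen \cite{Il} and Tonegawa \cite{To}. It also holds for the self-dual abelian Higgs flow, by Parise, Pigati and Stern \cite{PPS}. For \eqref{pgl} in the plane, the energy is quantized in the accelerated time scale \cite{BOS3}.

The closest earlier work concerns the \emph{stationary} equation in dimension $d\ge3$. Pigati and Stern \cite{PS} proved that its multiplicities lie in $\{1\}\cup[2,+\infty)$, and that each of these values occurs on a plane. Their examples are rescalings of the helical filaments of D\'avila, del Pino, Medina and Rodiac \cite{DDMR} (see also \cite{CJ}). As observed in \cite{PPS}, integrality is therefore not to be expected for the flow. However, these examples have infinite energy and rest on a screw symmetry which no closed filament possesses. They also appear to be very unstable, so one cannot simply bend them and let them evolve. To our knowledge, no non-integral limit was known under \eqref{H0}, nor any limit which loses multiplicity continuously. We construct both.

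\medskip

Write $x=(x',x'')\in\R^2\times\R^{d-2}$, and for $0\le t<1$ let
\[
\Gamma_t=\{|x'|^2=2(1-t),\ |x''|^2=2(d-3)(1-t)\}.
\]
This is a smooth mean curvature flow: a shrinking circle if $d=3$, and a shrinking $\mathbb S^1\times\mathbb S^{d-3}$ if $d\ge4$. Our first result answers the integrality question in the setting of \cite{BOS1}.

\begin{thm}\label{thA}
Let $d\ge3$ and let $\theta\ge2$ be a real number. There exist initial data satisfying \eqref{H0}, with $|u_\e^0|\le1$ and $u_\e^0=1$ outside a fixed ball, such that as $\e\to0$,
\[
\mu_\e^t\rightharpoonup\pi\theta\,\q H^{d-2}\llcorner\Gamma_t\quad\text{for all }t\in[0,1),\qquad\mu_\e^t\rightharpoonup0\quad\text{for all }t\ge1.
\]
\end{thm}

Our second result has no stationary counterpart.

\begin{thm}\label{thB}
Let $d\ge3$, $\theta_0\in(2,4)$ and $P=\{x'=0\}$. There exist a sequence $\e\to0$, initial data satisfying \eqref{H1} with $|u_\e^0|\le1$, a time $t_*>0$ and a Lipschitz function $\Theta$ on $[0,t_*]$ such that
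\[
\mu_\e^t\rightharpoonup\pi\Theta(t)\,\q H^{d-2}\llcorner P\quad\text{for all }t\in[0,t_*),
\]
and
\[
\Theta(0)=\theta_0,\qquad\Theta(t_*)=2,\qquad-4\le\Theta'\le-1\quad\text{a.e.}
\]
\end{thm}

Thus a single flow runs through all the multiplicities in $(2,\theta_0]$. Its support is flat and does not move, and yet it dissipates energy at a positive rate. Brakke's inequality is strict at every time of an interval, with an absolutely continuous defect. So the evolution of the limiting energy is not described by motion by mean curvature together with sudden losses of mass.

\medskip

Let us explain the mechanisms. A bundle of $n$ filaments of degree one, at mutual distances $\e^a$, has multiplicity $n+an(n-1)$. The filaments repel each other, and the problem is to keep them together.

For Theorem \ref{thA}, we use data which are invariant under a rotation of angle about $\e^a$. At larger scales only finitely many instabilities remain, and we remove them by a shooting argument based on the Brouwer degree. This gives a lower bound on the multiplicity at a final time. The monotonicity formula matches it with the upper bound at time $0$. No linearization is needed.

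For Theorem \ref{thB}, we construct a travelling wave along which a vortex of degree two opens up into two filaments. A virial identity shows that the wave dissipates an energy of order one per unit length. The opening is therefore spread over a length of order $|\ln\e|$. At the scale $|\ln\e|^{1/2}$, the multiplicity is then constant in space but not in time.

Our results do not say whether every smooth flow can carry a non-integral multiplicity, nor whether continuous dissipation can occur under \eqref{H0}. A formal computation suggests that $\Theta'=-2$; we prove only the bounds above.

\medskip

Section \ref{s2} contains a planar lower bound used in both proofs. Theorem \ref{thA} is proved in Section \ref{s3}. The travelling waves are constructed and studied in Section \ref{s4}, and Theorem \ref{thB} is deduced in Section \ref{s5}.

Throughout, $L=|\ln\e|$, and constants $C,c>0$ do not depend on $\e$. We argue along sequences $\e\to0$, and extract subsequences without further mention. Planar discs are written $D(a,r)$, and $D_r=D(0,r)$. For a planar map, $Jv=\det\nabla v$.

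\section{Clusters of vortices in the plane}\label{s2}

Consider points $a_1,\dots,a_N$ depending on $\e$, with degrees $n_1,\dots,n_N$. Assume that the limits $\sigma_{ij}=\lim\ln|a_i-a_j|/\ln\e\in[0,+\infty]$ exist. We call $\sigma>0$ \emph{regular} if it differs from all the $\sigma_{ij}$. Then $\sigma_{ij}>\sigma$ is an equivalence relation, whose classes are the \emph{clusters} at scale $\e^\sigma$. They have diameter $o(\e^\sigma)$, and their mutual distances are $\gg\e^\sigma$. We denote by $n_c$ the total degree of a cluster $c$, and set
\[
S(\sigma)=\sum_cn_c^2 .
\]
This way of counting energy, scale by scale, also underlies \cite{PS}.

\begin{lem}\label{cluster}
Let $v_\e\in\q C^1(D_2,\CC)$ satisfy $|v_\e|\le1$ and $E_\e(v_\e;D_2)\le CL$. Assume that $|v_\e|\ge1/2$ on $D_2\setminus D_1$, with degree $n$ there, and let $\beta\in(0,1)$. There exist points $a_1,\dots,a_N$, each within $\e^\beta$ of a zero of $v_\e$, and integers $n_i$ of sum $n$, with $N$ and $n_i$ independent of $\e$, such that the following hold. For every Lipschitz $\xi$ with compact support in $D_2$,
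\begin{equation}\label{jac}
\Big|\int\xi\,Jv_\e-\pi\sum_in_i\xi(a_i)\Big|\le C\e^\beta L\|\nabla\xi\|_\infty .
\end{equation}
Moreover,
\begin{equation}\label{low1}
\liminf\frac{E_\e(v_\e;D_2)}{\pi L}\ge(1-\beta)\sum_i|n_i|+\int_0^\beta S(\sigma)\,d\sigma\ge|n| .
\end{equation}
Finally, if $\omega_\e$ is a union of boundedly many discs of radius $\e^\beta$, then
\begin{equation}\label{low2}
\liminf\frac{E_\e(v_\e;D_2\setminus\omega_\e)}{\pi L}\ge\int_0^\beta S(\sigma)\,d\sigma .
\end{equation}
\end{lem}

\begin{proof}
We use the ball construction of Jerrard and Sandier, in the form of \cite[Theorem 4.1]{SS}. Suppose that $\e$ is small and that a map $v$ has energy $E\le\e^{-1/2}$ on an open set $\Omega\subset\R^2$. Then finitely many disjoint closed discs, of total radius $1/2$, cover the part of $\{||v|-1|\ge\e^{1/8}\}$ at distance more than $\e$ from $\partial\Omega$. The sum $D$ of the absolute values of their degrees is at most $CE/|\ln\e|$, and they carry an energy at least $\pi D(\ln\frac1{D\e}-C)$.

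Apply this to $v_\e(2\e^\beta\cdot)$, whose parameter is $\e^{1-\beta}/2$, and scale back. We get discs of total radius $\e^\beta$, outside of which $|v_\e|\ge1-o(1)$ in $D_{3/2}$. Let $a_i$ and $n_i$ be the centres and degrees of those with non zero degree. Then $\sum|n_i|$ is bounded, and the discs carry an energy at least $\pi(1-\beta)L\sum|n_i|-C$. The estimate \eqref{jac} is the Jacobian estimate \cite[Theorem 6.1]{SS} for this family of discs.

Let $[\sigma_1,\sigma_2]\subset(0,\beta)$ consist of regular values, and choose one point in each cluster. The annuli of radii $\e^{\sigma_2}$ and $\e^{\sigma_1}$ around these points are disjoint. Except for a set of radii of measure $O(\e^\beta)$, their circles avoid $\omega_\e$ and all the discs. On such a circle, of radius $r$, we have $\frac12\int|\nabla v_\e|^2\ge(1-o(1))\pi n_c^2/r$. So these circles carry an energy at least $\pi L\int_{\sigma_1}^{\sigma_2}S-o(L)$. Annuli which correspond to disjoint intervals are disjoint, and \eqref{low1} and \eqref{low2} follow.
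\end{proof}

\section{Finite energy solutions with non-integral density}\label{s3}

\subsection{The initial data}

Write $\theta=n+an(n-1)$, where $n=\lfloor\theta\rfloor\ge2$. Then $0\le a<1/2$. We set
\[
m=\lceil L^2\e^{-a}\rceil,\qquad\delta=\frac1{mL},\qquad k=d-3 .
\]
Let $x'=\rho_1e^{i\phi}$. Let $\rho_2=|x''|$ if $d\ge4$, and $\rho_2=x_3$ if $d=3$. The variable $w=\rho_1+i\rho_2$ ranges over the closure of an open quadrant or half-plane $\Pi$. For $p\in\Pi$, let $\Gamma(p)=\{w=p\}$. These manifolds move by mean curvature when
\begin{equation}\label{ode}
\dot p_1=-1/p_1,\qquad\dot p_2=-k/p_2 .
\end{equation}
Here and below, terms containing $k$ are omitted if $d=3$. We have $\Gamma_t=\Gamma(q(t))$, where $q(t)=\sqrt{1-t}\,(\sqrt2+i\sqrt{2k})$.

Our maps depend only on $(w,\phi)$ and are $2\pi/m$-periodic in $\phi$. The flow preserves these symmetries, by uniqueness. A \emph{slice} is the restriction to a fixed value of $\phi$.

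Let $\mathsf v(z)=z/\max(1,|z|)$, and let $\chi$ be a cut-off function supported in $D_1$ and equal to $1$ on $D_{1/2}$. For $b\in\CC^n$ with $|b_j|\le1/8$, we put $z=w-q(0)$ and define
\[
u^0_{\e,b}=G(w)\prod_{j=1}^n\mathsf v\Big(\frac{z-\chi(z)z_j(\phi)}\e\Big),\qquad z_j(\phi)=b_j+j\delta e^{im\phi}.
\]
Here $G=\exp(-in(1-\chi(z/A))\arg z)$ with $A=4|q(0)|$, and $\arg z$ is a continuous argument on $\overline\Pi\cap\{|z|\ge A/2\}$. Then $u^0_{\e,b}$ is Lipschitz on $\R^d$, has modulus at most $1$, and equals $1$ for $|z|\ge A$.

\begin{lem}\label{data}
We have $E_\e(u^0_{\e,b})\le CL$. Assume that $b_\e\to b$. Then, outside any neighborhood of $\bigcup_j\Gamma(q(0)+b_j)$ and for small $\e$, the maps $u^0_{\e,b_\e}$ have modulus $1$ and uniformly bounded gradient. If $b=0$, then
\[
\limsup\mu_\e^0(\R^d)\le\pi\theta\,\q H^{d-2}(\Gamma_0).
\]
\end{lem}

\begin{proof}
The second assertion follows from the definition, so only the region $|z|\le1/2$ matters. There the potential has bounded integral, and
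\[
|\nabla u^0_{\e,b}|^2\le(1+Cm^2\delta^2)\Big(\sum_jg_j\Big)^2,
\]
where $g_j=|z-z_j|^{-1}$ if $|z-z_j|>\e$, and $g_j=\sqrt2/\e$ otherwise. On $D_{1/2}$,
\[
\int g_j^2\le2\pi L+C,\qquad\int g_ig_j\le2\pi\ln\frac1{|z_i-z_j|}+C\quad(i\ne j).
\]
By Jensen's formula, the mean of $\ln|z_i-z_j|$ over $\phi$ is at least $\ln\delta$, whatever $b$ is. So the mean over $\phi$ of $\int_{D_{1/2}}e_\e\,dz$ is at most
\[
(1+o(1))\,\pi\big(nL+n(n-1)|\ln\delta|\big)=(\pi\theta+o(1))L .
\]
It remains to insert the volume factor $\q H^{d-2}(\Gamma(w))$, which is continuous in $w$.
\end{proof}

\subsection{Localizing the vorticity}

Fix $T\in(0,1)$, and choose $r_1>0$ such that $D(q(t),3r_1)\subset\Pi$ for $t\le T$. Let $q(t)+F_t(z)$ be the solution of \eqref{ode} issued from $q(0)+z$. Choose $r_2\in(0,1/8)$ such that $|F_t(z)|\le r_1/2$ for $|z|\le r_2$ and $t\le T$. The parameter $b$ ranges over the polydisc $\q B=\overline D_{r_2}^{\,n}$, and $u_{\e,b}$ is the solution with data $u^0_{\e,b}$.

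\begin{lem}\label{conf}
Let $b_\e\to b$ in $\q B$, and $\Sigma_t=\bigcup_j\Gamma(q(t)+F_t(b_j))$. For every $c>0$, the solutions $u_{\e,b_\e}$ satisfy
\[
\sup_{t\le T}\mu_\e^t(\{\dist(\cdot,\Sigma_t)\ge c\})\to0 .
\]
Moreover, for small $\e$, we have $|u_{\e,b_\e}(x,t)|\ge1/2$ whenever $t\le T$ and $\dist(x,\Sigma_t)\ge c$.
\end{lem}

\begin{proof}
We use the squared distance as a test function, following \cite{AS,JS2,Lin}. Let $\eta(x,t)$ be smooth, positive off $\Sigma_t$, and constant for large $|x|$. Near each component $\Gamma(p(t))$ of $\Sigma_t$, we require $\eta=\frac12|w-p(t)|^2$. There $\nabla^2\eta\le\mathrm{Id}$, and by \eqref{ode}
\[
\partial_t\eta-\Delta\eta+2=\frac{(\rho_1-p_1)^2}{\rho_1p_1}+k\frac{(\rho_2-p_2)^2}{\rho_2p_2}\le C\eta .
\]
Elsewhere $\eta$ is bounded from below. With $u=u_{\e,b_\e}$, the local energy identity therefore gives
\[
\frac d{dt}\int\eta\,e_\e(u)=\int(\partial_t\eta-\Delta\eta)e_\e(u)+\nabla^2\eta(\nabla u,\nabla u)-\eta|\partial_tu|^2\le C\int\eta\,e_\e(u).
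\]
As $\int\eta\,d\mu_\e^0\to0$, Gronwall's lemma proves the first assertion.

The clearing-out theorem \cite[Theorem 1]{BOS1} provides $\eta_1>0$ with the following property. If $\e<r\le\sqrt t$ and
\begin{equation}\label{clear}
r^{2-d}\int e_\e(u)(y,t-r^2)\,e^{-|y-x|^2/4r^2}dy\le\eta_1\ln(r/\e),
\end{equation}
then $|u(x,t)|\ge1/2$. Take $r=\min(r_0,\sqrt t)$, with $r_0$ small. The region $|y-x|>c/2$ contributes at most $CLr^{2-d}e^{-c^2/16r^2}$ to the left-hand side. The rest contributes $o(L)$ if $r=r_0$, and at most $Cr^2$ if $r=\sqrt t$, by Lemma \ref{data}. Distinguishing $r\ge\sqrt\e$ and $r<\sqrt\e$, we obtain \eqref{clear} for $t\ge4\e^2$, when $r_0$ and then $\e$ are small.

For $t\le4\e^2$, rescale by $\e$ around $x$. The rescaled data are bounded, and converge locally uniformly to a constant of modulus one. So do the rescaled solutions on the time interval $[0,4]$.
\end{proof}

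\subsection{The shooting argument}

For $1\le l\le n$, the function $f_l(z)=z^l/|z|^{l-1}$ is Lipschitz. Define $\q F:\CC^n\to\CC^n$ by $\q F_l(b)=\sum_jf_l(b_j)$.

\begin{lem}\label{vander}
We have $|\q F(b)|\ge c|b|$, and $\q F$ has non zero degree at the origin.
\end{lem}

\begin{proof}
For $\tau\in[0,1]$, let
\[
\q F^\tau_l(b)=\sum_{b_j\ne0}|b_j|^{1-\tau}\big(|b_j|^{\tau-1}b_j\big)^l .
\]
The weights $|b_j|^{1-\tau}$ are positive, and the numbers $|b_j|^{\tau-1}b_j$ take at most $n$ distinct non zero values. By the Vandermonde determinant, $\q F^\tau(b)=0$ only if $b=0$. Now $\q F^0=\q F$ is homogeneous of degree one, which gives the lower bound. The map $\q F^1$ is holomorphic with an isolated zero, so it has positive degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
\emph{Step 1: choice of the parameter.} Now let $z=w-q(T)$. Let $\xi_l$ be Lipschitz, supported in $D_{2r_1}$, and equal to $f_l$ on $D_{3r_1/2}$. We define a continuous map $\Psi_\e:\q B\to\CC^n$ by
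\[
\Psi_{\e,l}(b)=\frac1{2\pi}\int_0^{2\pi}I_l(\phi)\,d\phi,\qquad I_l(\phi)=\frac1\pi\int\xi_l\,Ju_{\e,b}(\cdot,\phi,T)\,dz .
\]
An integration by parts gives $|I_l'(\phi)|\le C\int_{D_{2r_1}}|\partial_\phi u||\nabla_zu|\,dz$. The energy in one period is at most $CL/m$. Hence
\begin{equation}\label{slices}
|I_l(\phi)-\Psi_{\e,l}(b)|\le CL/m\le C\e^a/L\quad\text{for all }\phi .
\end{equation}

Let $b_\e\to b$. By Lemma \ref{conf}, the zeros of the slices at time $T$ converge to the points $F_T(b_j)$. By homotopy in time, the degree around each of these points is the number of indices $j$ which give it. Apply Lemma \ref{cluster} to a slice of energy at most $CL$, and use \eqref{slices}. We get
\[
\Psi_\e(b_\e)\to\q F(F_T(b_1),\dots,F_T(b_n)).
\]
As the sequence $b_\e$ was arbitrary, the convergence is uniform on $\q B$. The limit vanishes only at $0$. It has non zero degree, because $F_t$ is an isotopy which fixes $0$. So for small $\e$ there exists $b_\e$ with $\Psi_\e(b_\e)=0$, and $b_\e\to0$. We set $u_\e=u_{\e,b_\e}$.

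\emph{Step 2: lower bound at time $T$.} Apply Lemma \ref{cluster} on $D_{2r_1}$, with $\beta=1/2>a$, to the slice of least energy. Let $\sigma<a$ be regular, and choose a point $a_c$ in each cluster. By \eqref{jac} and \eqref{slices},
\[
\sum_cn_cf_l(a_c)=o(\e^\sigma),\qquad1\le l\le n .
\]
If all the $n_c$ are non negative, Lemma \ref{vander} shows that $a_c=o(\e^\sigma)$ whenever $n_c\ne0$. Then there is only one such cluster, and $S(\sigma)=n^2$. If this happens for all regular $\sigma<a$, the middle term in \eqref{low1} is at least $an^2+(1-a)n=\theta$.

Otherwise, $\sum|n_c|\ge n+2$ for some $\sigma<a$, hence for all larger $\sigma$, and $\sum|n_i|\ge n+2$. The middle term in \eqref{low1} is then at least $n+2(1-a)>\theta$.

In both cases, every slice has energy at least $(\pi\theta-o(1))L$.

\emph{Step 3: conclusion.} Let $t_\e\to t$ in $[0,T]$. By Lemma \ref{conf}, the measures $\mu_\e^{t_\e}$ are tight and their limit is carried by $\Gamma_t$. Since $m\to\infty$, this limit is invariant under a group of isometries which acts transitively on $\Gamma_t$. So it equals $\pi\vartheta\,\q H^{d-2}\llcorner\Gamma_t$ for some $\vartheta\ge0$.

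By Struwe's monotonicity formula \cite{St,BOS1}, the function
\[
t\mapsto(1-t)^{-\frac{d-2}2}\int e^{-\frac{|x|^2}{4(1-t)}}\,d\mu_\e^t
\]
is non-increasing on $[0,1)$. As $\Gamma_t=\sqrt{1-t}\,\Gamma_0$, its value at $t_\e$ converges to $c_d\vartheta$, where $c_d>0$ depends only on $d$. Its value at $0$ is at most $c_d\theta+o(1)$, by Lemma \ref{data}. Its value at $T$ is at least $c_d\theta-o(1)$, by Step 2. Hence $\vartheta=\theta$.

We have thus obtained the convergence uniformly on $[0,T]$, in any metric for the weak convergence of finite measures. The family $u^0_{\e,b}$ does not depend on $T$. A diagonal argument, in which $T\to1$ slowly as $\e\to0$, gives the convergence on $[0,1)$, together with that of the total masses. The assertion for $t\ge1$ follows, since the total energy is non-increasing.
\end{proof}

\section{PDE analysis of the travelling waves}\label{s4}

\subsection{Statement of the results}

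In the rest of the paper, points of $\R^3$ are written $(w,s)$, with $w=x+iy$. Let $R=\e^{-2}$, so that $\ln R=2L$ and $\ln(R/\e)=3L$. Let $\q X$ be the convex set of maps $v\in H^1(D_R,\CC)$ such that $v=w^2/|w|^2$ on $\partial D_R$ and
\[
|v|\le1,\qquad v(-w)=v(w),\qquad v(\bar w)=\overline{v(w)},\qquad xy\operatorname{Im}v\ge0 .
\]
We look for solutions of
\begin{equation}\label{tw}
\Delta U+\partial_sU+\frac1{\e^2}U(1-|U|^2)=0\quad\text{in }D_R\times\R,\qquad U(\cdot,s)\in\q X .
\end{equation}
Then $U(w,s-t)$ solves \eqref{pgl} in the cylinder, and large values of $s$ correspond to the past. Elliptic estimates give $|\nabla U|\le C/\e$.

We write $U_s=\partial_sU$, $e=e_\e(U)$, $V=V_\e(U)$ and $h=e-|U_s|^2$. A slice now means a fixed value of $s$. Fix a radial function $\zeta$ supported in $D_3$, with $0\le\zeta\le1$, $\zeta=1$ on $D_2$ and $\sqrt\zeta$ smooth. We use the following integrals over slices:
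\[
H(s)=\int_{D_R}h,\qquad K(s)=\int_{D_R}|U_s|^2,\qquad\theta_\e(s)=\frac1{\pi L}\int\zeta h,\qquad p(s)=\int_{D_2}2V .
\]
Equation \eqref{tw} gives
\begin{equation}\label{cons}
\partial_sh=|U_s|^2+\Div_w(U_s\cdot\nabla_wU),\qquad\text{hence}\qquad H'=K .
\end{equation}
The vorticity set is $\q V=\{|U|\le1/2\}$. Its \emph{exit height} is
\[
s_e=\sup\{s:\ (w,s)\in\q V\text{ for some }w\text{ with }1\le|w|\le R/2\},
\]
with $s_e=-\infty$ if there is no such point.

\begin{prop}\label{exist}
For small $\e$, there is a solution of \eqref{tw} such that
\[
0\le H\le(12+o(1))\pi L,\quad H(0)=10\pi L,\quad s_e<+\infty,\quad\limsup_{s\to+\infty}\theta_\e(s)\ge4-o(1).
\]
For $s>s_e$, it has degree $2$ on the circles $|w|=r$, $1\le r\le R/2$.
\end{prop}

From now on $U$ is this solution. Note that
\begin{equation}\label{bounds}
\int_\R K\,ds\le CL,\qquad\int_{D_R}e=H+K\le CL+K .
\end{equation}

\begin{defi}
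A sequence of heights $s_\e$ is \emph{calm} if $s_\e-s_e\to+\infty$ and $\int_{|s-s_\e|<A}K=o(L)$ for every $A>0$.
\end{defi}

We will see that, around a calm sequence, the energy concentrates on finitely many vertical lines. We call the sequence \emph{centred} if the only line is the axis $\{w=0\}$.

\begin{prop}\label{split}
If $s_\e$ is calm and not centred, then $\theta_\e(s_\e)\le2+o(1)$.
\end{prop}

\begin{prop}\label{reach}
There is a calm sequence such that $\theta_\e(s_\e)\le2+o(1)$.
\end{prop}

\begin{prop}\label{pot}
If $s_\e$ is calm and centred, and $\lim\theta_\e(s_\e)<4$, then
\[
\int_{s_\e}^{s_\e+1}p(s)\,ds\le3\pi+o(1).
\]
\end{prop}

\subsection{Pointwise estimates}

Over each closed quadrant of the $w$-plane, $U$ takes its values in a closed half-plane. So on any ball where $U$ does not vanish, its phase oscillates by at most $4\pi$. This is the purpose of the sign condition in $\q X$.

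\begin{lem}\label{point}
Let $\e>0$ and $\kappa\in[0,1]$. Let $u=\rho e^{i\varphi}$ solve
\begin{equation}\label{drift}
\Delta u+\kappa\,\partial_su+\e^{-2}u(1-|u|^2)=0
\end{equation}
in the unit ball $B_1$, with $1/2\le\rho\le1$ and $\operatorname{osc}\varphi\le4\pi$. Then on $B_{3/4}$ we have $\|u\|_{\q C^{1,1/2}}\le C$ and $1-\rho\le C\e^2$.
\end{lem}

\begin{proof}
We have $\Div(e^{\kappa s}\rho^2\nabla\varphi)=0$ and
\[
\big(-\Delta-\kappa\partial_s+\e^{-2}\rho(1+\rho)\big)(1-\rho)=\rho|\nabla\varphi|^2 .
\]
If $\nabla u$ is bounded on a ball, the maximum principle gives $1-\rho\le C\e^2$ on smaller balls. Then $\Delta u$ is bounded there, whence the $\q C^{1,1/2}$ estimate.

So it is enough to bound $\nabla u$ in the interior. If this failed, the usual selection of points and rescaling would give solutions on balls exhausting $\R^3$, with $\kappa\to0$, $\e\to\e_\infty\in[0,+\infty]$, $|\nabla u|\le2$ and $|\nabla u(0)|=1$. They converge in $\q C^1_{\rm loc}$. The limit has a bounded phase with $\Div(\rho^2\nabla\varphi)=0$, so $\varphi$ is constant by Moser's Liouville theorem. If $\e_\infty=0$, then $\rho=1$. Otherwise $\Delta\rho+\e_\infty^{-2}\rho(1-\rho^2)=0$ with $1/2\le\rho\le1$, and $\rho$ is constant again. This contradicts $|\nabla u(0)|=1$.
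\end{proof}

\begin{cor}\label{canon}
Let $u_\e=U(X_\e+r_\e\,\cdot)$ be rescalings of solutions of \eqref{tw}, whose domains exhaust $\R^3$. Here $\e\ll r_\e\le1$, or only $\e\ll r_\e$ if $U_s=0$. Assume that their vorticity sets converge locally to a subset of finitely many lines $\{a_i\}\times\R$. Then, away from these lines, the rescaled potential tends to $0$ locally uniformly, and
\[
u_\e\to e^{i\alpha}\prod_i\Big(\frac{w-a_i}{|w-a_i|}\Big)^{n_i}\quad\text{in }\q C^1_{\rm loc},
\]
where $\alpha\in\R$ and $n_i$ is the degree around $a_i$.
\end{cor}

\begin{proof}
Lemma \ref{point} gives the assertion on the potential, and the convergence to a map $u_*$ of modulus one. The degree around a line which lies over an open quadrant is zero. Hence the quotient of $u_*$ by the product has a single-valued and bounded phase $\psi$. It solves $\Delta\psi+\kappa\partial_s\psi=0$ off the lines, for some $\kappa\in[0,1]$. Lines have zero capacity, so $\psi$ is a bounded entire solution, and therefore a constant.
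\end{proof}

\subsection{Construction of the wave}

For $v\in\q X$, let $\Psi(v)=\int_{D_R}\frac{x^2-y^2}{|w|}Jv$.

\begin{lem}\label{pass}
If $v_\e\in\q X$ and $\Psi(v_\e)=0$, then $E_\e(v_\e)\ge(12-o(1))\pi L$.
\end{lem}

\begin{proof}
We may assume that $E_\e(v_\e)\le CL$. Extend $v_\e$ by $w^2/|w|^2$. After an approximation which keeps the symmetries, we may assume that $v_\e$ is smooth and $|\Psi(v_\e)|\le\e$. Apply Lemma \ref{cluster} to $v_\e(R\,\cdot)$, whose parameter is $\e^3$. As $\beta<1$ is arbitrary, it suffices to show that $S(\sigma)\ge4$ for all regular $\sigma<\beta$.

Since $\sum n_c=2$, the only other possibility is that two clusters have degree $1$ and the others have degree $0$. Let $a,a'$ be points of these two clusters, and $r=\e^{3\sigma}$, so that $|a-a'|\gg r$. By \eqref{jac}, the Jacobian equals $\pi(\delta_a+\delta_{a'})$ up to $o(r)$, in the dual of the Lipschitz norm. It is also invariant under $w\mapsto-w$ and $w\mapsto\bar w$. Testing with $(r-\dist(\cdot,\{a,a'\}))_+$, we find $a'=-a+o(r)$ and $\bar a=\pm a+o(r)$. Then $|\Psi(v_\e)|/R=2\pi|a|+o(r)\gg\e^3$, a contradiction.
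\end{proof}

The next lemma is a special case of the analysis of non-minimizing solutions in \cite{BBH,CM}. We include the short argument.

\begin{lem}\label{stat}
Let $v_\e\in\q X$ solve $-\Delta v=\e^{-2}v(1-|v|^2)$. Then either $E_\e(v_\e)=(6+o(1))\pi L$, or
\[
E_\e(v_\e)=(12+o(1))\pi L,\qquad\{|v_\e|\le1/2\}\subset D_{C\e},\qquad\int\zeta e_\e(v_\e)=(4+o(1))\pi L .
\]
\end{lem}

\begin{proof}
By \cite[Chapter X]{BBH}, the maps $v_\e(R\,\cdot)$ converge to a map of modulus one, in $\q C^1_{\rm loc}$ of the closed unit disc minus finitely many interior points. The Pohozaev identity reads
\begin{equation}\label{poho}
\int_{D_r}2V=r\int_{\partial D_r}\Big(\frac{|\partial_\tau v|^2-|\partial_\nu v|^2}2+V\Big).
\end{equation}
For $r=R$, it gives $\int2V\le4\pi$. Since $|\nabla v|\le C/\e$, the vorticity set consists of boundedly many cores, of diameter $O(\e)$ and at mutual distances $\gg\e$.

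Blowing up at a core gives a non constant entire solution with finite potential. By \cite{BMR}, its degree $n_i$ is not zero and it satisfies $\int2V=\pi n_i^2$. So $\sum n_i=2$ and $\sum n_i^2\le4$. As $v$ is even, a core at the origin has even degree, and the other cores come in pairs. This leaves two cases: one core of degree $2$ at the origin, or two cores of degree $1$ at points $\pm a$.

In the second case $|a|\ge cR$. Indeed, otherwise choose $|a|\ll r\ll R$. By Corollary \ref{canon}, the right-hand side of \eqref{poho} tends to $4\pi$. The left-hand side tends to $2\pi$, since Lemma \ref{point} gives $V\le C\e^2\dist(\cdot,\{\pm a\})^{-4}$ away from the cores.

In both cases, Corollary \ref{canon} shows that $e_\e(v)=(n_i^2+o(1))/(2r^2)$ at distance $r$ from a core, for $\e\ll r\ll R$. The energies follow by integration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
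We regard $s$ as an evolution variable with Lyapunov function $H$, as is usual for elliptic systems in cylinders (see for instance \cite{FSV}).

Let $\gamma_1$ minimize $E_\e$ on $\q X$. Truncating the modulus, or replacing $\operatorname{Im}v$ by $\operatorname{sign}(xy)|\operatorname{Im}v|$, does not increase the energy of a symmetric map. So $\gamma_1$ minimizes among symmetric maps, and is a smooth solution. A competitor with two simple vortices at $\pm R/2$ shows that $E_\e(\gamma_1)\le6\pi L+C$. The map $\gamma_{-1}(w)=-\gamma_1(iw)$ is another minimizer in $\q X$, and $\Psi(\gamma_{-1})=-\Psi(\gamma_1)$. Let $\gamma_\tau\in\q X$, $\tau\in[-1,1]$, be the segment joining them.

For $\Lambda>0$, consider \eqref{tw} on $D_R\times(-\Lambda,\Lambda)$, with the conditions $U(\cdot,\Lambda)=\gamma_\tau$ and $U_s(\cdot,-\Lambda)=0$. Solutions are the fixed points of the map $W\mapsto U$, where $U$ solves
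\[
(-\Delta-\partial_s+3\e^{-2})U=\e^{-2}(4-|W|^2)W
\]
with the same boundary conditions. We let this map act on the closed convex subset of $L^2$ defined by the four pointwise conditions of $\q X$. As $t(4-t^2)\le3$ on $[0,1]$, the maximum principle shows that this set is preserved. The map is continuous in $(\tau,W)$ and bounded, with values in $H^2$. By the continuation theorem of Leray-Schauder and Browder \cite{Bro}, some connected set $\q C$ of solutions $(\tau,U)$ meets both $\tau=-1$ and $\tau=1$.

The $H^2$ regularity justifies \eqref{cons}, so every solution satisfies
\[
E_\e(U(\cdot,-\Lambda))=H(-\Lambda)\le H(0)\le H(\Lambda)\le E_\e(\gamma_\tau).
\]
For $\tau=\pm1$, minimality forces $K=0$, that is $U=\gamma_{\pm1}$. Hence the continuous function $\Psi(U(\cdot,-\Lambda))$ vanishes at some point of $\q C$. At this point, $H(0)\ge(12-o(1))\pi L$ by Lemma \ref{pass}. For $\tau=1$, we have $H(0)\le6\pi L+C$. So $H(0)=10\pi L$ at some point of $\q C$.

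Let $\Lambda\to\infty$, with $\e$ fixed. By elliptic estimates, we obtain a solution of \eqref{tw} such that $H(0)=10\pi L$, and $H$ is bounded and non negative. Thus $K$ is integrable. As $s\to+\infty$, every $\q C^1$ limit of the translates of $U$ is therefore a stationary solution in $\q X$, of energy $H(+\infty)\ge10\pi L$. For small $\e$, it falls under the second case of Lemma \ref{stat}. This gives all the remaining assertions.
\end{proof}

\subsection{Limiting measures and the virial identity}

Equation \eqref{drift} is the stationary Ginzburg-Landau equation on $\R^3\times\mathbb S^1$ with the metric $|dw|^2+ds^2+e^{2\kappa s}d\vartheta^2$, for maps which do not depend on $\vartheta$. So we may use the following results of Pigati and Stern \cite[Theorem 1.1, Corollary 1.5 and Section 2.1]{PS}. Apart from the values of the density, they build on earlier work of Bethuel, Brezis, Orlandi, Smets, Lin and Rivi\`ere.

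\begin{thm}[\cite{PS}]\label{PS}
Let $u_\e$ solve \eqref{drift} on open sets which exhaust $\R^3$, with $\kappa_\e\to\kappa$ and with energy $O(L)$ on compact sets. Then $e_\e(u_\e)/(\pi L)$ converges to the sum of a smooth density and of a $1$-rectifiable measure $\mu$, and the following hold.
\begin{enumerate}
\item The density of $\mu$ lies a.e. in $\{1\}\cup[2,+\infty)$.
\item If $\tau$ denotes the unit tangent, then $\int(\tau\cdot\nabla_\tau Y+\kappa Y_3)e^{\kappa s}d\mu=0$ for all $Y\in\q C^1_c(\R^3,\R^3)$.
\item For each $t\in(0,1)$, $\spt\mu$ is the local Hausdorff limit of $\{|u_\e|\le t\}$.
\item $V_\e(u_\e)$ and $e_\e(u_\e)-\frac12|u_\e\times\nabla u_\e|^2$ are bounded in $L^1_{\rm loc}$.
\end{enumerate}
\end{thm}

For rescalings of $U$, the smooth density vanishes by Lemma \ref{point}. For a function $\chi(w)$ with compact support, we introduce the slice integral $P_\chi=\int U_s\cdot(\nabla\chi\cdot\nabla_wU)$. By \eqref{cons},
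\begin{equation}\label{loc}
\frac d{ds}\int\chi h=\int\chi|U_s|^2-P_\chi .
\end{equation}

\begin{lem}\label{lines}
Let $r=\e^{\sigma+o(1)}\le1$ with $0\le\sigma<1$, and let $|z_\e|\le3R/4$. Assume that $\int_{|s-s_\e|<Ar}K=o(rL)$ for every $A$. Then the measure $\mu$ associated with $U((z_\e,s_\e)+r\,\cdot)$ is a finite sum $\sum f_i\q H^1\llcorner(\{a_i\}\times\R)$, with $f_i\in\{1\}\cup[2,+\infty)$. Moreover, for $\xi\in\q C_c^1(\R^2)$,
\[
\frac1{\pi(1-\sigma)L}\int\xi\Big(\frac{w-z_\e}r\Big)h(w,s_\e)\,dw\to\sum_if_i\xi(a_i).
\]
\end{lem}

\begin{proof}
By \eqref{bounds}, Theorem \ref{PS} applies, and $\mu$ has finite mass in every horizontal slab of bounded height. By \eqref{loc} and the Cauchy-Schwarz inequality, the integral in the statement varies by $o(L)$ when the height varies by $O(r)$. The difference $e-h=|U_s|^2$ does not contribute to the limit. So $\mu$ is invariant under vertical translations, and we conclude by (1).
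\end{proof}

For a calm sequence, take $r=1$ and $z_\e=0$. The lines satisfy $|a_i|\le1$, and $\theta_\e(s_\e)\to\sum f_i$. On the annulus $3<|w|<R/4$, the nearby slices have degree $2$ and $|U|\ge1-C\e^2$. So they carry there an energy at least $8\pi L-C$. Averaging over a unit interval of heights, we get
\begin{equation}\label{four}
\theta_\e(s_\e)\le\frac{H(s_\e)}{\pi L}-8+o(1)\le4+o(1).
\end{equation}

We now turn to second moments of the energy, in the spirit of \cite{JS1,BOS2}. Set
\[
Q_\chi=e\,\Delta\chi-\nabla^2\chi(\nabla_wU,\nabla_wU),\qquad N_\chi(s)=\int\chi h-P_\chi .
\]
Multiply \eqref{tw} by $\nabla\chi\cdot\nabla_wU$ and integrate over a slice. This gives $P_\chi'+P_\chi=-\int Q_\chi$. Together with \eqref{loc}, we obtain
\begin{equation}\label{virial}
N_\chi'=\int\chi|U_s|^2+\int Q_\chi .
\end{equation}
We use the weights $\chi=\frac12|w-a|^2\zeta((w-a)/\delta)$, with $\delta>0$ fixed. As $|\nabla\chi|^2\le C\chi$,
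\begin{equation}\label{Nbd}
\Big|N_\chi-\int\chi e\Big|\le\frac12\int\chi e+C\int_{\spt\chi}|U_s|^2 .
\end{equation}
On $D(a,2\delta)$, we have $Q_\chi=2V+|U_s|^2$.

Suppose that Corollary \ref{canon} applies around the slice with $r_\e=1$, and that $a$ is the only line in $\overline D(a,3\delta)$. Let $n$ be its degree. Then
\begin{equation}\label{flux}
\int Q_\chi=\int_{D(a,2\delta)}(2V+|U_s|^2)-\pi n^2+o(1).
\end{equation}
Indeed, the stress-energy tensor of the limit $u_*$ is divergence free. So the contribution of $\{|w-a|>2\delta\}$ tends to $-\delta\int_{\partial D(a,2\delta)}(|\partial_\tau u_*|^2-|\partial_\nu u_*|^2)$. This equals $-\pi n^2$, because the phase of $u_*$ is $n\arg(w-a)$ plus a harmonic function.

We write $\chi_0$ and $N_0$ in the case $a=0$, $\delta=1$, and we set $k(s)=\int_{D_2}|U_s|^2$. For $s\ge s_e+1$, Lemma \ref{point} bounds $e$ on $D_3\setminus D_2$. Hence
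\begin{equation}\label{rough}
N_0'\ge k-C,\qquad|\pi L\theta_\e'-k|\le C\qquad\text{for }s\ge s_e+1 .
\end{equation}

\subsection{Bounding the density by the potential}

\begin{lem}\label{perim}
Let $s_\e$ be calm, and let $a$ be one of its lines, of density $f$. Let $\delta$ be small, and assume that $\int_{s_\e}^{s_\e+1}\int_{D(a,2\delta)}2V\to\bar p$. Then $\bar p>0$. If $a\ne0$, then the degree around $a$ belongs to $\{-1,0,1\}$, and $f<2\bar p/\pi$.
\end{lem}

The use of a gradient bound to compare the Jacobian with the potential is taken from \cite{PS}. The link between the $H^{1/2}$ norm and the perimeter is classical; see for instance \cite{ABS}.

\begin{proof}
Translate so that $s_\e=0$. By symmetry, we may assume that $a$ lies in the closed first quadrant. Over the open quadrant, $\operatorname{Im}U>0$ by the strong maximum principle. So $U=\rho e^{i\varphi}$ there, with $0<\varphi<\pi$. The current $j=U\times\nabla U=\rho^2\nabla\varphi$ satisfies $\Div j=-j_3$ and $|j|^2\le j\cdot\nabla\varphi$.

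Suppose that $a$ lies in the open quadrant. For a cut-off function $\eta$ around the line, an integration by parts gives $\int\eta\,j\cdot\nabla\varphi=O(\sqrt L)$. By Theorem \ref{PS}(4), this contradicts $f>0$. So $a$ lies on an axis.

We first assume that $a>0$; the imaginary axis is treated in the same way. On a small upper half-circle around $a$, the phase $\varphi$ takes its end values in $\{0,\pi\}$. By reflection, the degree is $0$ or $\pm1$. Let
\[
G=(a-\delta,a+\delta)\times(0,\delta)\times(0,1),
\]
and let $G_0$ be its face in $\{y=0\}$. By symmetry, $\int_G2V\le\bar p/2+o(1)$.

\emph{Step 1: a short level curve.} Non constant entire solutions of $-\Delta u=u(1-|u|^2)$ satisfy $|\nabla u|^2<1-|u|^2$; see \cite{Sm}, where the result is credited to Farina. By compactness, there is $c_0\in(0,1)$ such that $|\nabla u|^2\le(1-c_0)(1-|u|^2)$ wherever $|u|\le1/2$. Set
\[
\omega(z)=\frac{1-|z|^2}{1-c_0}\quad\text{if }|z|\le\frac12,\qquad\omega(z)=1-|z|^2\quad\text{otherwise}.
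\]
The integral of $1-|z|^2$ over the upper half of $D_1$ is $\pi/4$. So we can fix $t<1$ such that the integral $I$ of $\omega$ over the upper half of $D_t$ exceeds $\pi/4$. A blow-up at scale $\e$ shows that
\[
\tfrac12\omega(U)|\nabla U|^2\le(1+o(1))\,2V\quad\text{on }G\cap\{|U|\le t\}.
\]
The coarea factor of $U$ is at most $|\nabla U|^2/2$. Hence $U$ has a regular value $z_0$ in the open upper half of $D_t$ such that
\[
\ell_\e:=\q H^1(G\cap U^{-1}(z_0))\le\frac{\bar p}{2I}+o(1).
\]
It now suffices to prove that $f\le\liminf\ell_\e$.

\emph{Step 2: approximating the trace of the phase.} On the face $y=\delta$ we have $|U|>t$. Choose there the argument of $U-z_0$ which is within $\pi/2$ of $\varphi$, and continue it along the segments parallel to the $y$-axis. On $G_0$ the map $U$ is real, so the argument obtained belongs to $2\pi M+(-\pi,0)$ for an integer $M=M(x,s)$. The function $M$ jumps only across the projection of the curve $U^{-1}(z_0)$, by $\pm1$ for each branch. So $|DM|(G_0)\le\ell_\e$.

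If $|U|>t$ on the whole segment, the argument stays within $\pi/2$ of $\varphi$. In that case $\varphi=\pi M$ at the foot of the segment. The set $G\cap\{|U|\le t\}$ is covered by $O(1/\e)$ balls of radius $\e$, since $V$ is bounded in $L^1$ and $|\nabla U|\le C/\e$. So its projection has area $O(\e)$. After truncating $M$ to the values $\{0,1\}$, we have
\[
|DM|(G_0)\le\ell_\e,\qquad\|\varphi-\pi M\|_{L^1(G_0)}\le C\e .
\]

\emph{Step 3: comparison.} Let $0\le\eta\le1$ be smooth, with compact support in $G\cup G_0$. Let $\eta_1\in\q C_c^\infty(G_0,[0,1])$ equal $1$ near $G_0\cap\spt\eta$. Let $g$ be the mollification of $\eta_1M$ at scale $\e$, and let $\psi$ be the harmonic extension of $\pi g$ to $\{y>0\}$. Then
\[
\int_{y>0}|\nabla\psi|^2=\frac\pi4\int_{\R^2}\frac{\|g(\cdot+b)-g\|_{L^2}^2}{|b|^3}\,db .
\]
The numerator is bounded. It is also at most $C|b|^2/\e$, and at most $|b\cdot DM|(G_0)+C|b|^2$. We use these three bounds for $|b|>1$, $|b|<\e$ and $\e\le|b|\le1$ respectively. Since $\int_0^{2\pi}|\cos|=4$, we obtain
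\[
\int_{y>0}|\nabla\psi|^2\le\pi L\ell_\e+C .
\]
On the other hand,
\[
\int_G\eta\,j\cdot\nabla(\varphi-\psi)=\int_G(\varphi-\psi)(\eta j_3-j\cdot\nabla\eta)-\int_{G_0}\eta(\varphi-\psi)j_2=O(\sqrt L).
\]
Indeed, $\varphi$ and $\psi$ are bounded, $|j|\le C/\e$, and $\|\eta(\varphi-\psi)\|_{L^1(G_0)}\le C\e$. By the Cauchy-Schwarz inequality,
\[
\int_G\eta|j|^2\le\pi L\ell_\e+o(L).
\]
By Theorem \ref{PS}(4) and symmetry, the left-hand side equals $\pi fL\int\eta(a,0,s)\,ds+o(L)$. Letting $\eta$ increase to $1$ gives $f\le\liminf\ell_\e$.

Finally, let $a=0$. We flatten the quadrant onto a half-plane by the bi-Lipschitz map which doubles the polar angle. We define $G$, $M$ and $\psi$ in the flattened coordinates. Lengths and Dirichlet integrals change by bounded factors, so the same three steps give $f\le C\bar p$.
\end{proof}

\subsection{Lines away from the axis}

\begin{proof}[Proof of Proposition \ref{split}]
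\emph{Step 1: moving to a better height.} One of the lines is not the axis. So by \eqref{Nbd}, $N_0\ge cL$ at some height in $[s_\e,s_\e+1]$. By \eqref{rough}, if $\lambda>0$ is small, then $N_0\ge cL/2$ on $[s_\e+1,s_\e+3\lambda L]$. By \eqref{bounds} and the Hardy-Littlewood maximal inequality, there is $s'_\e\in[s_\e+\lambda L,s_\e+2\lambda L]$ such that
\begin{equation}\label{max}
\int_{|s-s'_\e|<\ell}K\le C_\lambda\ell\quad\text{for all }\ell>0 .
\end{equation}
This sequence is calm, and it is not centred, by \eqref{Nbd}. Moreover, $\theta_\e(s_\e)\le\theta_\e(s'_\e)+C\lambda$ by \eqref{rough}. As $\lambda$ is arbitrarily small, it suffices to treat $s'_\e$.

Translate so that $s'_\e=0$. Every sequence of heights of size $o(L)$ is then calm. Let $a_i$, $f_i$ and $n_i$ be the lines at height $0$, their densities and their degrees. Fix a small $\delta$ such that the discs $D(a_i,4\delta)$ are disjoint, and let $\chi_i$ be the corresponding weights. By \eqref{max}, $K(0)\le C$. With Lemma \ref{lines}, this gives $N_{\chi_i}(0)=o(L)$. Using \eqref{max} again, we choose $\ell=\ell(\e)$ such that
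\[
1+\sum_i|N_{\chi_i}(0)|\ll\ell\ll L,\qquad K(-\ell)\le C .
\]

\emph{Step 2: the lines persist.} We claim that $\q V\cap(D_2\times[-2\ell,0])$ lies within $o(1)$ of the lines $a_i$. Otherwise, for some $\delta'<\delta$, this set has points with $w\notin\bigcup D(a_i,\delta')$. Let $t_\e$ be the largest height of such a point; then $t_\e\to-\infty$.

For $s\in[t_\e+1,0]$, Lemma \ref{point} bounds $e$ on the annuli $2\delta\le|w-a_i|\le3\delta$. So $N_{\chi_i}'\ge-C$ and $N_{\chi_i}\le o(L)$ on this interval. By \eqref{Nbd},
\[
\int_{t_\e+1}^{t_\e+2}\int\chi_ie=o(L).
\]
But $t_\e$ is calm, so the point at height $t_\e$ converges to a point of a vertical line of positive density. By the definition of $t_\e$, this line is at distance exactly $\delta'$ from some $a_i$, where $\chi_i>0$. This contradiction proves the claim.

Hence Corollary \ref{canon} and \eqref{flux} apply uniformly for $s\in[-\ell,0]$. Apply also \eqref{loc} with the weight $\zeta((w-a_i)/\delta)$. The corresponding integral of $h$ varies by $O(\ell)=o(L)$ on $[-\ell,0]$. So the densities $f_i$ are the same for all sequences of heights in this interval.

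\emph{Step 3: conclusion.} By \eqref{Nbd}, $N_{\chi_i}(-\ell)\ge-C$. Integrating \eqref{virial}, we get
\[
\int_{-\ell}^0\int_{D(a_i,2\delta)}2V\le(\pi n_i^2+o(1))\,\ell .
\]
So the integral over some unit subinterval is at most $\pi n_i^2+o(1)$, and we apply Lemma \ref{perim} there. It shows that $n_i\ne0$ for all $i$. If $a_i\ne0$, it shows that $|n_i|=1$ and $f_i<2$, so that $f_i=1$. If the axis is one of the lines, its degree $n_i$ is even, and $f_i\ge|n_i|\ge2$ by \eqref{low1}.

The lines other than the axis come in pairs $\pm a_i$ of equal degrees, and there is at least one pair. We have $\sum n_i=2$, and $\sum f_i\le4$ by \eqref{four}. Two pairs, or one pair together with the axis, would have total degree $0$ or $\pm4$. So there is one pair and nothing else, and $\sum f_i=2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reach}]
If $s_e=-\infty$, choose $s_\e<0$ such that $\int_{-\infty}^{s_\e+L}K\le1$. Since $H(s_\e)\le10\pi L$, we conclude by \eqref{four}.

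Otherwise, $\q V$ contains a point $(w_e,s_e)$ with $1\le|w_e|\le R/2$. If $w_e$ is bounded, we centre at $(0,s_e)$ and set $\Omega=\{|w|>1/2\}$. If $|w_e|\to\infty$, we centre at $(w_e,s_e)$ and set $\Omega=\R^2$. Theorem \ref{PS} gives a measure $\mu$ with $\mu(\Omega\times\R)>0$. By \eqref{bounds}, its mass in horizontal slabs of height one is uniformly bounded.

We claim that $\spt\mu\cap(\Omega\times\R)$ has points of arbitrarily large height. Suppose not. Let $\chi\in\q C^2(\R^2)$ be Lipschitz, with $\chi=0$ off $\Omega$ and $\nabla^2\chi>0$ on $\Omega$. Then $e^s\mu$ has finite mass on $\Omega\times\R$. So, after a cut-off, we may take $Y=(\nabla\chi,0)$ in Theorem \ref{PS}(2). We get $\int\nabla^2\chi(\tau,\tau)e^sd\mu=0$, so $\tau$ is vertical a.e. on $\Omega\times\R$. Vertical fields $Y$ then show that $\partial_s\mu=0$ there. Hence $\mu(\Omega\times\R)=0$, a contradiction.

The measures $L^{-1}K(s_e+s)\,ds$ converge locally to a finite measure. By the claim and a diagonal argument, we thus find points $(w_\e,s_\e)\in\q V$ such that $s_\e$ is calm and $1/4\le|w_\e|\le3R/4$. If $|w_\e|<1$, we conclude by Proposition \ref{split}. Otherwise $|w_\e|>R/2$. Then Lemma \ref{lines} gives lines of density at least $1$ through $w_\e$ and $-w_\e$. Adding their energy in the proof of \eqref{four}, we obtain $\theta_\e(s_\e)+2\le4+o(1)$.
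\end{proof}

\subsection{Upper bound for the potential}

\begin{proof}[Proof of Proposition \ref{pot}]
Let $\bar\theta=\lim\theta_\e(s_\e)<4$, and $\nu=2V\,dw\,ds$. We write $E(B)=\int_Be$, and denote by $p_r(s)$ and $K_r(s)$ the means of $p$ and $K$ over $(s-r,s+r)$. All balls below are centred in $D_3\times\R$.

\emph{Step 1: rough bounds.} In the usual monotonicity formula, the drift contributes at most $2E(B_r)/r$. Hence
\begin{equation}\label{mono}
\frac d{dr}\Big(\frac{e^{2r}}rE(B_r)\Big)\ge\frac{\nu(B_r)}{r^2},\qquad\text{and}\qquad E(B_r)\le CrL\quad\text{for }r\le1 .
\end{equation}
Suppose that $r\le1$ and $B_{2r}\cap\q V=\varnothing$. Then $q=1-|U|^2$ is at most $C\e^2/r^2$ on $B_{3r/2}$, by Lemma \ref{point}. It solves $-\Delta q-\partial_sq+2\e^{-2}|U|^2q=2|\nabla U|^2$. Multiplying by $q$ times a squared cut-off function, we get
\begin{equation}\label{free}
\nu(B_r)\le C(\e/r)^2E(B_{2r}).
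\end{equation}
Fix $\sigma<1$ and let $\e^\sigma\le r\le1$. If $B_{2r}$ meets $\q V$, then Theorem \ref{PS}, applied at scale $r$, gives $\nu(B_r)\le C_\sigma r$ and $E(B_{3r})\ge c_\sigma rL$. So in both cases $\nu(B_r)\le C_\sigma E(B_{3r})/L$. Covering a slab by such balls, we obtain
\begin{equation}\label{ui}
\nu(B_r)\le C_\sigma r,\qquad p_r\le C_\sigma(1+K_{4r}/L).
\end{equation}

Call a height $s\in[s_\e-1,s_\e+2]$ \emph{good} if $\sup_{r\le1}K_r(s)\le\lambda_\e L$. By the maximal inequality, we can choose $\lambda_\e\to0$ such that the other heights form a set of measure $o(1)$.

\emph{Step 2: structure of a good slice.} Let $\bar s$ be any sequence of good heights. Then $K(\bar s)=o(L)$, and the slice has energy $(\bar\theta+o(1))\pi L$ in $D_2$. Lemma \ref{lines} applies at this height, at all scales $r=\e^{\sigma+o(1)}\to0$ with $\sigma<1$.

Let $a$ be a point of largest modulus in $\{w\in D_2:(w,\bar s)\in\q V\}$. Since $s_\e$ is centred, $a\to0$. Set $\sigma_0=\min(1,\lim\ln|a|/\ln\e)$. Apply \eqref{low2} with any $\beta<\sigma_0$, for which $S=4$. It shows that the slice has energy at least $(4\sigma_0-o(1))\pi L$ in $D_2$, outside any bounded number of discs of radius $O(|a|)$. In particular, $\sigma_0\le\bar\theta/4<1$. Moreover, any finite family of distinct lines obtained at scale $|a|$, possibly from different centres in $D_1$, has total density at most
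\[
\frac{\bar\theta-4\sigma_0}{1-\sigma_0}<4 .
\]
There are lines through $a$ and $-a$. They have the same density, which must be $1$. There is no room for a second symmetric pair, and a line through $0$ must have density $1$. So the following holds for $r=|a|$.

\smallskip
$(*)$ \emph{The points of $\q V$ with $|w|<3$ and $|s-\bar s|=O(r)$ lie within $o(r)$ of the vertical lines through $a$, $-a$ and $0$. At scale $r$, each of these lines has density $0$ or $1$.}
\smallskip

Assume $(*)$ at a scale $r=\e^{\sigma+o(1)}\le|a|$, and let $\sigma<\sigma'<(1+\sigma)/2$. In the disc of radius $r/4$ around each of the three points, the slice has energy at most $(1-\sigma+o(1))\pi L$. This is less than $2(1-\sigma')\pi L$. So at scale $\e^{\sigma'}$ each disc contains at most one line, and its density is $1$. This line passes through $\pm a$ because $(\pm a,\bar s)\in\q V$, or through $0$ by symmetry. Thus $(*)$ holds at scale $\e^{\sigma'}$. By iteration, it holds at scale $\e^\sigma$ for every $\sigma\in(\sigma_0,1)$.

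\emph{Step 3: conclusion.} Fix $\bar\theta/4<\sigma_1<\sigma_2<1$. Let $X_1,X_2,X_3$ be the points $(\pm a,\bar s)$ and $(0,\bar s)$. For $\sigma\in[\sigma_1,\sigma_2]$ and $r=\e^\sigma$, we have
\[
p_r(\bar s)\le\sum_{l=1}^3\frac{\nu(B(X_l,r))}{2r}+o(1).
\]
Indeed, by $(*)$ and \eqref{free}, the part of the slab at distance more than $\delta r$ from the three lines has $\nu$-measure $o(r)$. What remains outside the three balls is covered by six balls of radius $2\delta r$. By \eqref{ui}, it has measure at most $C\delta r$, and $\delta$ is arbitrary.

By $(*)$, $E(B(X_l,\e^{\sigma_1}))\le(2\pi(1-\sigma_1)+o(1))\e^{\sigma_1}L$. We integrate \eqref{mono} between $\e^{\sigma_2}$ and $\e^{\sigma_1}$, and use \eqref{ui} for domination. This gives
\[
\int_{\sigma_1}^{\sigma_2}p_{\e^\sigma}(\bar s)\,d\sigma\le3\pi(1-\sigma_1)+o(1).
\]
As the sequence $\bar s$ was arbitrary, the estimate is uniform over good heights. Integrate it over $\bar s\in[s_\e-\e^{\sigma_1},s_\e+1+\e^{\sigma_1}]$. By \eqref{ui}, the heights which are not good contribute $o(1)$. Hence
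\[
(\sigma_2-\sigma_1)\int_{s_\e}^{s_\e+1}p\le3\pi(1-\sigma_1)+o(1),
\]
and it remains to let $\sigma_2\to1$.
\end{proof}

\section{Decay of the limiting density}\label{s5}

\subsection{The profile of the wave}

Let $s_1$ be the calm sequence given by Proposition \ref{reach}. By Proposition \ref{exist} and continuity, there is $s_0>s_1$ with $\theta_\e(s_0)=\theta_0$. For $t\ge0$, set
\[
\Theta_\e(t)=\theta_\e\big(\max(s_0-Lt,s_1)\big).
\]
By \eqref{rough}, $\Theta_\e(t)-Ct$ is non-increasing. By Helly's theorem, $\Theta_\e$ converges pointwise to a function $\Theta$, a priori with values in $[-\infty,+\infty)$. We have $\Theta(0)=\theta_0$. Let $t_*=\inf\{t:\Theta(t)\le2\}$.

\begin{prop}\label{profile}
We have $0<t_*<+\infty$ and $\Theta(t_*)=2$. The function $\Theta$ is Lipschitz on $[0,t_*]$, with $-4\le\Theta'\le-1$. Moreover, let $t<t_*$ and $s_\e=s_0-Lt+O(\sqrt L)$. Then
\begin{equation}\label{unit}
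L^{-1}e(w,s_\e+s)\,dw\,ds\rightharpoonup\pi\Theta(t)\,\q H^1\llcorner\{w=0\}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: there is no sudden drop.} Let $s_1\le s_-\le s_+$ be sequences of heights with $\liminf\theta_\e(s_+)>2$. By \eqref{bounds}, there is a calm sequence $s'\in[s_++L^{3/4},s_++2L^{3/4}]$ with $K(s')=o(L)$. By \eqref{rough}, $\liminf\theta_\e(s')>2$. So $s'$ is centred, by Proposition \ref{split}, and $N_0(s')=o(L)$ by Lemma \ref{lines} and \eqref{Nbd}.

There is also a height $s''\in[\max(s_--L^{3/4},s_1-1),s_-]$ with $K(s'')=o(L)$. This follows from \eqref{bounds} or from the calmness of $s_1$. By \eqref{Nbd}, $N_0(s'')\ge-o(L)$. Integrating \eqref{rough} up to $s'$, we get
\begin{equation}\label{lip}
\int_{s_-}^{s_++L^{3/4}}k\le C(s_+-s_-)+o(L),\qquad\sup_{[s_-,\,s_++L^{3/4}]}N_0\le C(s_+-s_-)+o(L).
\end{equation}
With \eqref{rough}, this shows that $|\Theta(t')-\Theta(t)|\le C(t'-t)$ whenever $t<t'$ and $\Theta(t)>2$. So $t_*>0$, the function $\Theta$ is Lipschitz up to $t_*$, and $\Theta(t_*)=2$ if $t_*$ is finite.

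\emph{Step 2: the vorticity stays on the axis.} Let $T<t_*$. Then $s_0-LT>s_1$ for small $\e$, and $\Theta_\e\to\Theta$ uniformly on $[0,T]$. So \eqref{lip} applies with $s_-=s_+$ anywhere in $[s_0-LT,s_0]$. Together with \eqref{Nbd}, it shows that $k$ and $\int\chi_0e$ have integral $o(L)$ over any unit subinterval of $[s_0-LT,s_0+L^{3/4}]$.

Thus, around any sequence of heights in $[s_0-LT,s_0+\frac12L^{3/4}]$, the measure of Theorem \ref{PS} is carried by the axis (enlarge $T$ slightly to treat the left end). The vorticity set converges to the axis as well. Since $k$ is negligible, the density on the axis is the limit of $\theta_\e$. By \eqref{lip} and \eqref{rough}, $\theta_\e=\theta_0+o(1)$ on $[s_0,s_0+L^{3/4}]$. This proves \eqref{unit}.

\emph{Step 3: the rate of decay.} By Step 2, Corollary \ref{canon} applies uniformly on $[s_0-LT,s_0]$. In particular, $U_s\to0$ locally uniformly away from the axis. So \eqref{loc}, \eqref{virial} and \eqref{flux} become
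\[
\pi L\theta_\e'=k+o(1),\qquad N_0'=(1+o(1))k+p-4\pi+o(1).
\]
Let $0\le t<t'\le T$ and $I_\e=[s_0-Lt',s_0-Lt]$. Within $o(L)$ of each end of $I_\e$, there are heights in $I_\e$ where $N_0=o(L)$. Integrating between them, we find
\[
\pi\big(\Theta(t)-\Theta(t')\big)=\lim\frac1L\int_{I_\e}k=4\pi(t'-t)-\lim\frac1L\int_{I_\e}p .
\]
Here we used that the integral of $p$ over any unit interval is bounded, by Theorem \ref{PS}(4). Since $k$ and $p$ are non negative, $-4\le\Theta'\le0$. In particular, $\Theta\le\theta_0<4$.

By \eqref{bounds}, after discarding $o(L)$ unit subintervals of $I_\e$, every sequence taken from the others is calm. Proposition \ref{pot} then gives $\lim\frac1L\int_{I_\e}p\le3\pi(t'-t)$. Hence $\Theta'\le-1$, and $t_*$ is finite.
\end{proof}

\subsection{End of the proof of Theorem \ref{thB}}

It suffices to treat $d=3$; in higher dimension, we take the solution independent of the additional variables. Extend $U$ by $w^2/|w|^2$ for $|w|>R$. Let $v$ be the solution of \eqref{pgl} on $\R^3$ with initial data $U(w,s_0+s)$, and let $\tilde v(w,s,t)=U(w,s_0+s-t)$.

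Both maps have modulus at most $1$, and both solve the equation in $D_R\times\R$. As $u\mapsto|u|^2u$ is monotone, $z=|v-\tilde v|$ satisfies $\partial_tz-\Delta z\le\e^{-2}z$ there. The maximum principle on $\{|x|,|y|<R/2\}$ gives
\[
z\le2e^{2t/\e^2}\sum_\pm\big(e^{(\pm x-R/2)/\e}+e^{(\pm y-R/2)/\e}\big).
\]
Since $R=\e^{-2}$, we have $z\le\exp(-\e^{-2})$ for $|w|\le R/4$ and $t\le L^2$. By parabolic estimates, $e_\e(v)-e_\e(\tilde v)\to0$ uniformly for $|w|\le R/8$ and $t\le L^2$.

Finally, set $\e'=\e/\sqrt L$ and
\[
u_{\e'}(X,t)=v(\sqrt L\,X,Lt),\qquad X\in\R^3 .
\]
This solves (PGL$_{\e'}$) on $\R^3$, and $|\ln\e'|\sim L$. By \eqref{bounds}, the energy of $v(\cdot,0)$ in a ball of radius $\sqrt L$ is at most $CL^{3/2}$. The rescaling divides energies by $\sqrt L$, so \eqref{H1} holds.

Let $t<t_*$ and $A>0$. We consider the region $|w|\le A\sqrt L$, $|s-(s_0-Lt)|\le A\sqrt L$ of the wave. There, $e$ is bounded for $|w|\ge2$, by Lemma \ref{point}. It tends to $0$ along any sequence of points with $|w|\to\infty$, by Corollary \ref{canon} with no lines. So the part $|w|\ge2$ has energy $o(L)$ on each slice. The part $|w|\le2$ is described by \eqref{unit}, uniformly on unit intervals of heights. Summing over these intervals, we obtain
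\[
\mu_{\e'}^t\rightharpoonup\pi\Theta(t)\,\q H^1\llcorner P .
\]
Together with Proposition \ref{profile}, this proves Theorem \ref{thB}. \qed

\end{document}
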